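\documentclass{amsart}
\usepackage{amssymb}

\newtheorem*{thma}{Theorem~A}
\newtheorem*{thmb}{Theorem~B}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{fact}[thm]{Fact}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{claim}{Claim}[thm]
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}

\newcommand\s{\subseteq}
\newcommand\br{\blacktriangleright}
\renewcommand{\restriction}{\mathbin\upharpoonright}
\renewcommand\mid{\mathrel{|}\allowbreak}
\newcommand\lex{\mathrm{lex}}
\DeclareMathOperator{\cf}{cf}
\DeclareMathOperator{\cl}{cl}
\DeclareMathOperator{\otp}{otp}
\DeclareMathOperator{\dom}{dom}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\sk}{Sk}
\DeclareMathOperator{\hgt}{ht}
\DeclareMathOperator{\Osc}{Osc}
\DeclareMathOperator{\ssup}{ssup}

\title{Transformations of transfinite cubes}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
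\begin{abstract}
We prove in ZFC that $\omega_n\nrightarrow[\omega_1]^{n+1}_\omega$ for every positive integer $n$. That is, the $(n+1)$-element subsets of $\omega_n$ can be colored by natural numbers so that every uncountable set realizes every color. This was previously known for $n\le3$. By the Erd\H{o}s--Rado theorem, the dimension $n+1$ cannot be lowered in ZFC.

As an application, if $n\ge3$ and $\aleph_n\le2^{\aleph_0}$, then every Abelian group of size $\aleph_n$ has a coloring by natural numbers that takes all values on the sums of $n+1$ distinct elements of any uncountable set.
\end{abstract}
\maketitle

\section{Introduction}

Ramsey's theorem provides infinite homogeneous sets in all finite dimensions, starting from any infinite set. To obtain an uncountable homogeneous set, one needs an underlying set that grows with the dimension. Assuming GCH, the Erd\H{o}s--Rado theorem \cite{ER} gives an uncountable homogeneous set for every coloring $c:[\omega_n]^n\rightarrow\omega$. The statement fails one dimension higher, and this paper is about how badly it fails.

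\begin{defn}[Erd\H{o}s, Hajnal and Rado, \cite{EHR}]
$\kappa\nrightarrow[\omega_1]^d_\theta$ means that there is a coloring $c:[\kappa]^d\rightarrow\theta$ that maps $[X]^d$ onto $\theta$ for every uncountable $X\s\kappa$.
\end{defn}

Shore \cite{Shore} showed in 1974 that, in the constructible universe, $\omega_n\nrightarrow[\omega_1]^{n+1}_{\omega_1}$ holds for all positive $n$. Without additional axioms, progress has come one dimension at a time. Todorcevic introduced walks on ordinals in 1987 to prove $\omega_1\nrightarrow[\omega_1]^2_{\omega_1}$ \cite{Tod87}, and in 1994 he proved $\omega_2\nrightarrow[\omega_1]^3_\omega$ \cite{Tod94}. Very recently, Todorcevic and Zhang \cite{TZb} proved $\omega_3\nrightarrow[\omega_1]^4_\omega$, by separate arguments from a special $\omega_3$-Aronszajn tree, from a weak Kurepa tree with $\aleph_3$ many branches, and from $2^{\aleph_0}\ge\aleph_3$. Their introduction gives the history of the problem for general $n$, together with further conditional results. We settle the problem in all dimensions.

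\begin{thma} $\omega_n\nrightarrow[\omega_1]^{n+1}_\omega$ holds for every positive integer $n$.
\end{thma}

By the Erd\H{o}s--Rado theorem, one cannot lower the dimension or raise the cardinal $\omega_n$ in ZFC. For $n\ge2$, Chang's conjecture rules out $\omega_1$ many colors.

Our starting point is the work of Rinot and Zhang \cite{RZ}, who construct maps that transform complicated families into squares of stationary sets, and use them to reduce additive Ramsey problems to classical partition relations. Their results concern subsets of full size. Theorem~A is proved by transforming the cube $[X]^{n+1}$ of an arbitrary uncountable set into a square or a rectangle on which two-dimensional methods apply. It has an additive counterpart as well.

\begin{thmb} Suppose that $3\le n<\omega$ and $\aleph_n\le2^{\aleph_0}$. For every Abelian group $(G,+)$ of size $\aleph_n$, there is a coloring $d:G\rightarrow\omega$ with the following property. For every uncountable $X\s G$ and every $k<\omega$, there are distinct $x_0,\ldots,x_n\in X$ with $d(x_0+\cdots+x_n)=k$.
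\end{thmb}

In particular, this applies to $(\mathbb R,+)$ when $2^{\aleph_0}=\aleph_n$. The corresponding statement for $n=2$ is due to Feldman and Rinot \cite{FR}.

The proof of Theorem~A involves no case distinction on cardinal arithmetic. We first shrink $X$ so that all of its uncountable subsets generate the same elementary submodel $M$. Any finite part of $M$ then lies in the hull of $n$ points of $X$. The one remaining point performs two tasks: its position in a binary tree cuts this countable hull down to a finite set, and its position among the ordinals selects an element of that finite set. This is a form of the square-bracket operation of \cite{Tod87}. It recovers the ordinal $\min(M\setminus\delta)$ for club many $\delta<\sup(X)$.

The difficulty is to find a second object to compare with this ordinal, since the generators change with $\delta$. Two lemmas overcome it. Lemma~\ref{saving} shows that splitting levels of the tree can sometimes take the place of a generator, which frees a second point. Lemma~\ref{rectangle} shows that enough generators can be held fixed, as $\delta$ varies, to define a set with many gaps.

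We borrow several ideas. Recovering more than one ordinal by a square-bracket operation, and bringing in Moore's coloring \cite{Moore}, both occur in \cite{TZb}. The comparison of order types in Corollary~\ref{pairs} adapts the function $\Delta'$ of \cite{TZa}. The reflection argument of Lemma~\ref{blocks} is the standard one of oscillation theory \cite[\S8.1]{Tod07}, and the treatment of combs is the classical stepping-up argument of \cite{EHR}.

Two questions remain open here. We do not know whether Theorem~B needs its arithmetic hypothesis. We also do not know whether, for $n\ge3$, the failure of the Chang conjecture $(\omega_n,\omega_1)\twoheadrightarrow(\omega_1,\omega)$ is enough to get $\omega_1$ many colors in Theorem~A; see \cite[Theorem~1.2]{TZb} for a conditional result.

\subsection{Organization of this paper}
Section~\ref{warm} collects facts about Skolem hulls, trees and walks. Section~\ref{mappings} constructs the set mappings that allow us to save a generator.

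In Section~\ref{coloring}, we define the coloring, state its main property as Theorem~\ref{main}, and derive Theorems A and B.

Section~\ref{oscillation} develops the oscillation theory that we need, and Section~\ref{cases} proves Theorem~\ref{main}.

\subsection{Notation and conventions}
For a set of ordinals $a$, we let $\ssup(a):=\sup\{\alpha+1\mid\alpha\in a\}$. We say that $a$ \emph{accumulates at} $\delta$ iff $\sup(a\cap\delta)=\delta>0$. The set $\cl(a)$ consists of the elements of $a$ and the ordinals at which $a$ accumulates, and $a$ is \emph{closed} iff $a=\cl(a)$. Thus a nonempty closed set has a maximum. We write $a<b$ iff every element of $a$ is below every element of $b$. For any set $P$, $\min(P\setminus\delta)$ denotes the least ordinal in $P$ that is $\ge\delta$. The collection of sets of hereditary cardinality less than $\chi$ is $\mathcal H_\chi$.

\section{Warming up}\label{warm}

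From now on, fix an integer $n\ge3$ and the following objects:
\begin{itemize}
\item an injective sequence $\vec r=\langle r_\alpha\mid\alpha<\omega_n\rangle$ of functions from $\omega_{n-1}$ to $2$;
\item a sequence $\vec C=\langle C_\gamma\mid\gamma<\omega_n\rangle$ such that $C_0=\emptyset$, $C_{\gamma+1}=\{\gamma\}$, and, for limit $\gamma$, $C_\gamma$ is a club in $\gamma$ of order type $\cf(\gamma)$;
\item a sequence $\vec e=\langle e_\gamma\mid\gamma<\omega_n\rangle$ of injections $e_\gamma:\gamma+1\rightarrow\max\{|\gamma|,\aleph_0\}$.
\end{itemize}

\subsection{Skolem hulls}
Let $\mathfrak A:=(\mathcal H_{\omega_{n+1}},\in,\lhd,\vec r,\vec C,\vec e)$, where $\lhd$ is a well-ordering. Let $\sk(Z)$ denote the Skolem hull of $Z$ in $\mathfrak A$. Fix an enumeration $\langle f_j\mid j<\omega\rangle$ of the finitary functions definable in $\mathfrak A$ without parameters, so that $\sk(Z)$ is the set of their values on tuples from $Z$. Recall that a countable element of $\sk(Z)$ is a subset of $\sk(Z)$. In particular, $\sk(Z\cup\omega_0)=\sk(Z)$.

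\begin{lemma}\label{generators} Suppose that $i<m\le n$ and that $u\s\omega_m$ is finite and nonempty. Then there is $v\s u$ such that $\max(u)\in v$, $|v|\le m-i$, and $u\s\sk(v\cup\omega_i)$.
\end{lemma}
\begin{proof} We use induction on $m$. Let $\beta:=\max(u)$ and $u':=e_\beta[u\cap\beta]$, so that $u'\s\omega_{m-1}$. If $m=i+1$ or $u'=\emptyset$, let $v:=\{\beta\}$. Otherwise, get $v'\s u'$ from the inductive hypothesis, and let $v:=\{\beta\}\cup e_\beta^{-1}[v']$.
\end{proof}

\begin{defn} A set $X\s\omega_n$ is \emph{minimal} iff $\otp(X)=\omega_1$ and $\sk(Y)=\sk(X)$ for every uncountable $Y\s X$.
\end{defn}

Note that an uncountable subset of a minimal set is minimal.

\begin{lemma}\label{minimal} Every uncountable subset of $\omega_n$ has a minimal subset.
\end{lemma}
\begin{proof} By minimizing $n$ ordinals one after the other, find a subset $X$ of order type $\omega_1$ such that $\sup(\sk(Y)\cap\omega_i)=\sup(\sk(X)\cap\omega_i)$ for every uncountable $Y\s X$ and every $i\le n$.

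Given such a $Y$, we show by induction on $i\le n$ that $\sk(X)\cap\omega_i\s\sk(Y)$. This is clear for $i=0$. For $i>0$ and $\xi\in\sk(X)\cap\omega_i$, pick $\gamma\in\sk(Y)\cap\omega_i$ above $\xi$. Then $e_\gamma(\xi)\in\sk(X)\cap\omega_{i-1}\s\sk(Y)$, so that $\xi\in\sk(Y)$. The case $i=n$ gives $X\s\sk(Y)$.
\end{proof}

\begin{lemma}\label{next} Suppose that $P\prec\mathfrak A$, that $P\cap\omega_n$ accumulates at $\delta$, and that $\gamma:=\min(P\setminus\delta)$ is below $\omega_n$. Then $C_\gamma$ accumulates at $\delta$, and $\otp(C_\gamma\cap\delta)=\sup(P\cap\cf(\gamma))$.
\end{lemma}
\begin{proof} Since $P$ is closed under predecessors, $\gamma$ is a limit ordinal. The increasing enumeration of $C_\gamma$ belongs to $P$. It maps $P\cap\cf(\gamma)$ onto $P\cap C_\gamma$, which is cofinal in $P\cap\gamma=P\cap\delta$.
\end{proof}

\subsection{The tree}
A \emph{node} is a function $t:\nu\rightarrow2$ with $\nu<\omega_{n-1}$. For two $\s$-incomparable binary sequences $s,t$, let $\Delta(s,t)$ be the least ordinal at which they differ. We write $\Delta(\alpha,\beta)$ for $\Delta(r_\alpha,r_\beta)$. For $X\s\omega_n$ and a node $t$, let
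$$X(t):=\{\alpha\in X\mid t\s r_\alpha\},$$
and say that $t$ is \emph{$X$-large} iff $X(t)$ is uncountable. For $\beta<\omega_n$ and $\nu<\omega_{n-1}$, let
$$r_\beta^\nu:=(r_\beta\restriction\nu){}^\smallfrown\langle1-r_\beta(\nu)\rangle.$$
Thus $X(r^\nu_\beta)$ is the set of $\alpha\in X\setminus\{\beta\}$ with $\Delta(\alpha,\beta)=\nu$.

\begin{defn} A set $X\s\omega_n$ is \emph{comb-free} iff, for every $b:\omega_{n-1}\rightarrow2$, the set $\{\Delta(r_\alpha,b)\mid\alpha\in X,\ r_\alpha\neq b\}$ is countable.
\end{defn}

\begin{lemma}\label{splitting} Suppose that $X$ is comb-free.
\begin{enumerate}
\item Every $X$-large node has two incomparable $X$-large extensions.
\item Let $\chi$ be a large regular cardinal, and let $N\prec\mathcal H_\chi$ be countable, with $\vec r,X\in N$. If $t\in N$ is a node and $\beta\in X(t)\setminus N$, then, for infinitely many $\nu\ge\dom(t)$, the node $r^\nu_\beta$ is $X$-large and belongs to $N$.
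\end{enumerate}
\end{lemma}
\begin{proof} (1) If $t$ is a counterexample, fix $b:\omega_{n-1}\rightarrow2$ that extends all the $X$-large extensions of $t$. Uncountably many $\alpha\in X(t)$ have the same value $\nu=\Delta(r_\alpha,b)$. They share the node $r_\alpha\restriction(\nu+1)$, which is therefore an $X$-large extension of $t$. But $b$ does not extend it.

(2) Since $X(t)$ is an element of $N$ and not a subset of $N$, $t$ is $X$-large. By Clause~(1), there is an $X$-large $s\in N$ with $t\s s\nsubseteq r_\beta$. Pick $\alpha\in X(s)\cap N$, and let $\nu:=\Delta(\alpha,\beta)$, so that $\dom(t)\le\nu<\dom(s)$. The set $\{\Delta(\alpha,\gamma)\mid\gamma\in X\setminus\{\alpha\}\}$ is a countable element of $N$, and hence $\nu\in N$. So $r_\beta^\nu=s\restriction(\nu+1)$ is an $X$-large node in $N$. As $r_\beta\restriction(\nu+1)$ is also in $N$, we may repeat the argument with this node in place of $t$.
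\end{proof}

\subsection{Walks inside a closed set}
Let $A\s\omega_n$ be closed and nonempty, with transitive collapse $\pi$. For $\gamma\in A$, let $C^A_\gamma:=\pi^{-1}[C_{\pi(\gamma)}]$. This set is closed below its supremum, and if $|A|\le\aleph_l$, then its order type is at most $\omega_l$.

For every nonempty $z\s\omega_n$ with $|z|\le n$, fix an enumeration $\langle A^z_j\mid j<\omega\rangle$ of the nonempty closed subsets of $\omega_n$ of size $\le\aleph_{n-|z|}$ that are elements of $\sk(z)$.

\begin{defn} For such a $z$ and for $\xi<\theta<\omega_n$, the set $\Gamma_z(\xi,\theta)$ is computed as follows. Let $A:=A^z_j$ for the least $j$ such that $A^z_j$ meets $[\xi,\theta)$, and let $\gamma_0:=\max(A)$. If $C^A_{\gamma_i}$ meets $[\xi,\theta)$, then stop and let $\Gamma_z(\xi,\theta):=C^A_{\gamma_i}$. Otherwise, continue with $\gamma_{i+1}:=\min(C^A_{\gamma_i}\setminus\theta)$. If a step cannot be carried out, then $\Gamma_z(\xi,\theta)$ is undefined.
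\end{defn}

The next lemma is the usual analysis of the last step of a walk (cf.~\cite[Lemma~2.11]{RZ}).

\begin{lemma}\label{walk} Suppose that $z\s P\prec\mathfrak A$, and that both $P\cap\omega_n$ and some $A^z_j$ accumulate at $\delta$. Then there are $\zeta<\delta$ and $C\in P$ such that:
\begin{itemize}
\item $C$ is closed below its supremum, accumulates at $\delta$, and has order type at most $\omega_{n-|z|}$;
\item $\Gamma_z(\xi,\theta)=C$ whenever $\zeta<\xi<\theta<\delta$ and $C$ meets $[\xi,\theta)$.
\end{itemize}
\end{lemma}
\begin{proof} Let $j$ be least such that $A:=A^z_j$ accumulates at $\delta$, and note that $\delta\in A$. Let $\gamma_0:=\max(A)$. Suppose that $\gamma_i\in A\cap P$ is defined and $\gamma_i\ge\delta$. If $C^A_{\gamma_i}$ does not accumulate at $\delta$, then $\gamma_i>\delta$, and we let $\gamma_{i+1}:=\min(C^A_{\gamma_i}\setminus\delta)$. This ordinal equals $\min(C^A_{\gamma_i}\setminus\alpha)$ for all large enough $\alpha\in P\cap\delta$, so it is in $P$.

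The sequence is decreasing, and so we reach an $i$ for which $C:=C^A_{\gamma_i}$ accumulates at $\delta$. Let $\zeta<\delta$ bound the finitely many sets $A^z_{j'}\cap\delta$ for $j'<j$ and $C^A_{\gamma_{i'}}\cap\delta$ for $i'<i$. Then $\zeta$ and $C$ are as required.
\end{proof}

\section{Saving a generator}\label{mappings}

In this section, a \emph{set mapping on $\omega_m$} is a $\s$-preserving map from $[\omega_m]^{<\omega}$ to itself. Any map $F$ from $[\omega_m]^{<\omega}$ to itself is dominated by the set mapping $v\mapsto\bigcup_{v'\s v}F(v')$. We make this replacement tacitly after each definition below.

The first lemma goes back to Kuratowski \cite{Kur}.

\begin{lemma}\label{kuratowski} For every $m\le n$, there is a set mapping $E_m$ on $\omega_m$ such that every nonempty finite $u\s\omega_m$ has a subset $v$ with $\max(u)\in v$, $|v|\le m+1$, and $u\s E_m(v)$.
\end{lemma}
\begin{proof} Let $E_0(v):=\ssup(v)$. For $m>0$, let $E_m(\emptyset):=\emptyset$, and for $v$ with maximum $\beta$, let $E_m(v):=\{\beta\}\cup e_\beta^{-1}[E_{m-1}(e_\beta[v\cap\beta])]$. Now argue as in Lemma~\ref{generators}.
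\end{proof}

Our aim is to draw two of these $m+1$ points from a prescribed infinite set. We use Todorcevic's subadditive functions, with the convention that $\rho(\beta,\beta)=0$.

\begin{fact}[Todorcevic, {\cite[\S3.1 and \S9.1]{Tod07}}]\label{rho} For every positive integer $m$, there is $\rho:[\omega_m]^2\rightarrow\omega_{m-1}$ such that, for all $\alpha<\beta<\gamma<\omega_m$ and $\mu<\omega_{m-1}$:
\begin{enumerate}
\item $\rho(\alpha,\gamma)\le\max\{\rho(\alpha,\beta),\rho(\beta,\gamma)\}$;
\item $\rho(\alpha,\beta)\le\max\{\rho(\alpha,\gamma),\rho(\beta,\gamma)\}$;
\item $|\{\xi<\beta\mid\rho(\xi,\beta)\le\mu\}|<\aleph_{m-1}$.
\end{enumerate}
\end{fact}

\begin{lemma}\label{above} For $1\le m\le n$, there is a set mapping $G_m$ on $\omega_m$ with the following property. For every finite $u\s\omega_m$ and every infinite $B\s\omega_m$ with $u<B$, there are $v\s u$ with $|v|\le m-1$ and $\nu<\nu'$ in $B$ such that $u\s G_m(v\cup\{\nu,\nu'\})$.
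\end{lemma}
\begin{proof} We use recursion on $m$. Let $\rho$ be given by Fact~\ref{rho}. For $\alpha<\beta<\omega_m$, let
$$S_{\alpha,\beta}:=\{\xi\le\beta\mid\rho(\xi,\beta)\le\rho(\alpha,\beta)\},$$
and let $\pi_{\alpha,\beta}:S_{\alpha,\beta}\rightarrow\omega_{m-1}$ be the transitive collapse. If $m=1$, let $G_1(v)$ be the union, over all $\alpha<\beta$ in $v$, of the finite sets
$$\{\xi\le\beta\mid\rho(\xi,\beta)\le\rho(\alpha,\beta)+|S_{\alpha,\beta}|\}.$$
If $m>1$, let $G_m(v)$ be the union, over all $\alpha<\beta$ in $v$, of the sets
$$\pi_{\alpha,\beta}^{-1}[E_{m-1}(v')\cup G_{m-1}(v')],\quad\text{where }v':=\pi_{\alpha,\beta}[v\cap S_{\alpha,\beta}].$$

Let $u$ and $B$ be given. We may assume that $u\ne\emptyset$ and $\otp(B)=\omega$. For $\nu\in B$, let $\mu_\nu:=\max\{\rho(\xi,\nu)\mid\xi\in u\}$.

$\br$ Suppose that $\rho(\nu,\nu')\ge\mu_{\nu'}$ for some $\nu<\nu'$ in $B$. Then $u\s S_{\nu,\nu'}$. If $m=1$, then $v:=\emptyset$ works. If $m>1$, write $\pi:=\pi_{\nu,\nu'}$, and apply Lemma~\ref{kuratowski} to $\pi[u\cup\{\nu'\}]$, whose maximum is $\pi(\nu')$. This gives $v\s u$ with $|v|\le m-1$ and $\pi[u]\s E_{m-1}(\pi[v\cup\{\nu'\}])$, as required.

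$\br$ Otherwise, $\rho(\nu,\nu')<\mu_{\nu'}$ for all $\nu<\nu'$ in $B$. By Fact~\ref{rho}(1), it follows that $\mu_{\nu'}\le\mu_\nu$. After shrinking $B$, we may thus fix $\mu$ and $\alpha\in u$ such that $\mu_\nu=\rho(\alpha,\nu)=\mu$ for all $\nu\in B$.

If $m=1$, pick $\nu'\in B$ with $|B\cap\nu'|>\mu$, and pick $\nu\in B\cap\nu'$ maximizing $\rho(\nu,\nu')$. Then $|S_{\nu,\nu'}|>\mu$, and hence $u\s G_1(\{\nu,\nu'\})$.

If $m>1$, then Clauses (1) and (2) of Fact~\ref{rho} give $S_{\alpha,\nu}=S_{\alpha,\nu'}\cap(\nu+1)$ for all $\nu<\nu'$ in $B$. So $\pi:=\bigcup_{\nu\in B}\pi_{\alpha,\nu}$ is an order-preserving map into $\omega_{m-1}$ whose domain includes $u\cup B$. The inductive hypothesis gives $v_0\s u$ with $|v_0|\le m-2$ and $\nu<\nu'$ in $B$ such that $\pi[u]\s G_{m-1}(\pi[v_0\cup\{\nu,\nu'\}])$. Then $v:=v_0\cup\{\alpha\}$ works, as witnessed by the pair $\alpha<\nu'$.
\end{proof}

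\begin{lemma}\label{saving} For $1\le m\le n$, there are a set mapping $F_m$ on $\omega_m$ and a map $K_m:[\omega_m]^{<\omega}\rightarrow[\omega_m]^{\le\omega}$ with the following property. For every finite $u\s\omega_m$ and every infinite $B\s\omega_m\setminus K_m(u)$, there are $v\s u$ and $\nu<\nu'$ in $B$ such that:
\begin{itemize}
\item $|v|\le m-1$ and $u\s F_m(v\cup\{\nu,\nu'\})$;
\item if $u\ne\emptyset$ and $B\s\max(u)$, then $\max(u)\in v$.
\end{itemize}
\end{lemma}
\begin{proof} Let $F_1:=G_1$ and $K_1(u):=\ssup(u)$. For $m>1$, let
$$F_m(v):=v\cup G_m(v)\cup\bigcup\nolimits_{\beta\in v}e_\beta^{-1}[F_{m-1}(e_\beta[v\cap\beta])].$$
Let $K_m(\emptyset):=\emptyset$, and for $u$ with maximum $\beta$, let $K_m(u):=e_\beta^{-1}[K_{m-1}(e_\beta[u\cap\beta])]$.

Suppose that $u$ and $B$ are given. The case $u=\emptyset$ is trivial, so let $\beta:=\max(u)$. If $B\cap\beta$ is finite, as it must be when $m=1$, apply Lemma~\ref{above} to $u$ and $B\setminus(\beta+1)$. Otherwise, apply the inductive hypothesis to $e_\beta[u\cap\beta]$ and $e_\beta[B\cap\beta]$, pull the result back along $e_\beta$, and add $\beta$ to the resulting subset of $u$.
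\end{proof}

Let $(F,K)$ be the $\lhd$-least pair as in the preceding lemma for $m=n$. It is definable in $\mathfrak A$, so that $F(u)\cup K(u)\s\sk(u)$ for every finite $u\s\omega_n$.

\begin{defn}\label{phi} For a finite $u\s\omega_n$, let $u^*$ be the set of ordinals below $\omega_n$ that have the form $f_j(\vec x)$, where $j<|u|$ and $\vec x$ is a tuple from $u$. Let $\Phi(u):=F(u)^*$.
\end{defn}

Note that $\Phi(u)$ is a finite subset of $\sk(u)$, and that $u\s F(v)$ implies $u^*\s\Phi(v)$.

\section{The coloring}\label{coloring}

We use the following two theorems.

\begin{fact}[Todorcevic, \cite{Tod94}]\label{base} $\omega_2\nrightarrow[\omega_1]^3_\omega$.
\end{fact}

\begin{fact}[Moore, \cite{Moore}]\label{moore} There is $h:[\omega_1]^2\rightarrow\omega$ such that, for all uncountable $S,T\s\omega_1$ and every $k<\omega$, there are $\sigma\in S$ and $\tau\in T$ with $\sigma<\tau$ and $h(\sigma,\tau)=k$.
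\end{fact}

Fix such an $h$, and fix an arbitrary coloring $c^-:[\omega_{n-1}]^n\rightarrow\omega$. We need some further notation.
\begin{itemize}
\item For every countably infinite $L\s\omega_n$, fix an injective enumeration of $L$ in type $\omega$. For $\nu\in L$, let $L[\nu]$ be the finite set of elements enumerated no later than $\nu$.
\item For a finite $w\s\omega_n$, let $L_0(w):=\sk(w)\cap\omega_n$ and $L_{j+1}(w):=\sk(\cl(L_j(w)))\cap\omega_n$. These sets are countable. Let $\hgt(w):=\sk(w)\cap\omega_1$, which is a countable ordinal.
\item For a finite $H\s\omega_n$ and $\alpha<\omega_n$, let $\alpha_n:=\alpha$. For $i=n,\ldots,1$, let $\theta_i:=\min(H\setminus\alpha_i)$ and $\alpha_{i-1}:=e_{\theta_i}(\alpha_i)$. Then let $\Lambda(H,\alpha):=\{\theta_1,\ldots,\theta_n\}$.
\item For sets of ordinals $C,C'$, let $\Osc(C,C'):=\{\min(C'\setminus\xi)\mid\xi\in C\}$.
\item For $\theta<\theta'<\omega_n$, let $o(\theta,\theta')$ be the least $k<\omega$ such that $\Osc(C_\theta,C_{\theta'})$ has a $(k+2)$-th largest element $\xi$, and $\otp(C_\theta\cap\xi)>\otp(C_{\theta'}\cap\xi)$.
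\end{itemize}
Some of these operations are partial. Whenever the next definition calls for an undefined value, or does not produce a natural number, the color is $0$.

\begin{defn}\label{defc} Let $\Omega:=\omega_n\setminus\omega_{n-1}$. We define $c:[\Omega]^{n+1}\rightarrow\omega$ as follows. Given $u=\{u_0<\cdots<u_n\}$, write $\beta:=u_n$ and $\nu_i:=\Delta(u_i,\beta)$ for $i<n$.
\begin{enumerate}
\item If $\nu_0<\nu_1<\cdots<\nu_{n-1}$, let $c(u):=c^-(\{\nu_0,\ldots,\nu_{n-1}\})$.
\item If $\nu_1>\nu_0>\nu_i$ whenever $2\le i<n$, let $H:=\Phi(\{u_2,\ldots,u_n,\nu_0,\nu_1\})$ and
$$c(u):=o(\min(H\setminus u_0),\min(H\setminus u_1)).$$
\item If $\nu_0>\nu_i$ whenever $1\le i<n$, let $w:=u\setminus\{u_0\}$, $H:=L_n(w)[\nu_0]$, and
$$c(u):=h(\hgt(\Lambda(H,u_0)),\hgt(w)).$$
\item Otherwise, let $j$ be least such that $\nu_j=\max_{i<n}\nu_i$. Set
\begin{align*}
w&:=u\setminus\{u_j\},& z&:=\{\alpha\in w\mid r_\alpha\le_{\lex}r_\beta\},\\
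\theta&:=\min(L_0(w)[\nu_j]\setminus u_j),& C&:=C_\theta\setminus\min(w),
\end{align*}
and let $c(u):=|\Osc(C,\Gamma_z(\min(C),\theta))|-2$.
\end{enumerate}
\end{defn}

Since $n\ge3$, the four clauses are mutually exclusive.

A \emph{tripod} is a triple $(t_0,t_1,t_2)$ of pairwise incomparable nodes such that $t_0<_{\lex}t_1<_{\lex}t_2$ and $\Delta(t_1,t_2)<\Delta(t_0,t_1)$.

\begin{thm}\label{main} Suppose that $X\s\Omega$ is minimal and comb-free, and that $(t_0,t_1,t_2)$ is a tripod of $X$-large nodes. For every $k<\omega$, there is $u\in[X(t_0)\cup X(t_1)\cup X(t_2)]^{n+1}$ that meets at least two of the sets $X(t_i)$ and satisfies $c(u)=k$.
\end{thm}

The proof occupies the last two sections. We first derive the theorems of the introduction.

\begin{proof}[Proof of Theorem~A] The cases $n=1,2$ are covered by Facts \ref{moore} and \ref{base}. For $n\ge3$, we may assume by induction that $c^-$ witnesses $\omega_{n-1}\nrightarrow[\omega_1]^n_\omega$. Since $|\Omega|=\aleph_n$, Lemma~\ref{minimal} reduces the theorem to showing that $c$ maps $[X]^{n+1}$ onto $\omega$ for every minimal $X\s\Omega$.

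$\br$ Suppose that $b$ witnesses that $X$ is not comb-free. Find an uncountable $Y\s X$ on which $g(\alpha):=\Delta(r_\alpha,b)$ is defined and strictly increasing. Then $\Delta(\alpha,\beta)=g(\alpha)$ for all $\alpha<\beta$ in $Y$. By Definition~\ref{defc}(1), the colors of $c$ on $[Y]^{n+1}$ are those of $c^-$ on $[g[Y]]^n$, and these are all the colors.

$\br$ Suppose that $X$ is comb-free. By Lemma~\ref{splitting}(1), there are incomparable $X$-large nodes $s<_{\lex}t_2$, and incomparable $X$-large extensions $t_0<_{\lex}t_1$ of $s$. Then $(t_0,t_1,t_2)$ is a tripod, and Theorem~\ref{main} applies.
\end{proof}

\begin{proof}[Proof of Theorem~B] As $\aleph_n\le2^{\aleph_0}$, we may choose $\vec r$ so that every $r_\alpha$ vanishes outside $\omega$, and we identify $r_\alpha$ with an element of ${}^\omega2$. Every subset of $\omega_n$ is then comb-free. Call $\min\{\Delta(\alpha,\beta)\mid\alpha\ne\beta\text{ in }u\}$ the \emph{depth} of $u$.

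By embedding $G$ in a divisible group, we may assume that it is a subgroup of a direct sum $\bigoplus_{\alpha\in\Omega}G_\alpha$ of countable groups. Given $g\in G$, consider the $(n+1)$-element subsets of its support that have the greatest depth. Among them, choose a set $u$ for which $\min_{\lex}\{r_\alpha\mid\alpha\in u\}$ is lexicographically least, and let $d(g):=c(u)$. If the support has at most $n$ elements, let $d(g):=0$.

Let an uncountable subset of $G$ be given. Only countably many elements share any one support. So, by the $\Delta$-system lemma and Lemma~\ref{minimal}, the set has elements $\langle g_\xi\mid\xi<\omega_1\rangle$ such that:
\begin{itemize}
\item the supports form a $\Delta$-system with a root $R$ and petals $\{\alpha^i_\xi\mid i<p\}$ of a fixed size $p\ge1$;
\item for some $m<\omega$ and some $s_0<_{\lex}\cdots<_{\lex}s_{p-1}$ in ${}^m2$, we have $s_i\s r_{\alpha^i_\xi}$ for all $i$ and $\xi$;
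\item the nodes $r_\alpha\restriction m$ for $\alpha\in R$ differ from each other and from every $s_i$;
\item for every $i<p$, the set $\{\alpha^i_\xi\mid\xi<\omega_1\}$ is minimal.
\end{itemize}
For $b\in[\omega_1]^{n+1}$, the support of $\sum_{\xi\in b}g_\xi$ is the union of a subset of $R$ and the sets $u^i_b:=\{\alpha^i_\xi\mid\xi\in b\}$. The latter are exactly its $(n+1)$-element subsets of depth $\ge m$. Hence $d(\sum_{\xi\in b}g_\xi)=c(u^{i(b)}_b)$, where $i(b)$ is the least $i$ that maximizes the depth of $u^i_b$.

Consider the points $y_\xi:=\langle r_{\alpha^i_\xi}\mid i<p\rangle$ of $({}^\omega2)^p$. Any two of them differ in every coordinate, and all but countably many are condensation points of the family. So a Cantor scheme yields a perfect set $P$ of condensation points, any two of which differ in every coordinate. Color each pair $\{q,q'\}$ from $P$ by the least $i$ that maximizes $\Delta(q(i),q'(i))$. By Galvin's theorem \cite[Theorem~19.7]{Kec}, a finite Borel coloring of the pairs from a perfect Polish space has a perfect homogeneous set. We may thus assume that all pairs from $P$ have the same color $i^*$.

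Choose $q_0,q_1,q_2\in P$ and $m'<\omega$ such that the three points differ below $m'$ in every coordinate, and the nodes $t_j:=q_j(i^*)\restriction m'$ form a tripod. For $j<3$, let $W_j$ be the uncountable set of $\xi$ for which $y_\xi$ agrees with $q_j$ below $m'$ in every coordinate. Suppose that $b\in[W_0\cup W_1\cup W_2]^{n+1}$ meets at least two of these sets. The depth of $u^i_b$ is then the minimum of $\Delta(q_j(i),q_{j'}(i))$ over the pairs $j\neq j'$ such that $b$ meets $W_j$ and $W_{j'}$. It follows that $i(b)=i^*$.

Now apply Theorem~\ref{main} to the set $\{\alpha^{i^*}_\xi\mid\xi\in W_0\cup W_1\cup W_2\}$ and the tripod $(t_0,t_1,t_2)$.
\end{proof}

\section{Oscillation}\label{oscillation}

For the rest of the paper, fix $X$ and $(t_0,t_1,t_2)$ as in Theorem~\ref{main}. Write
$$X_i:=X(t_i),\qquad M:=\sk(X),\qquad\lambda:=\sup(X).$$
We will often use minimality in the following form: for every uncountable $Y\s X$, each finite subset of $M$ lies in the hull of a finite subset of $Y$.

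Fix a large regular cardinal $\chi$. By a \emph{model} we mean a countable $N\prec\mathcal H_\chi$ containing $\mathfrak A$, $X$ and $(t_0,t_1,t_2)$. For a model $N$, let $\delta_N:=\sup(N\cap\lambda)$. As $\otp(X)=\omega_1$, we have $X\cap N=X\cap\delta_N$.

Fix a model $N_*$, and let $\mathcal T$ be the countable set of $X$-large nodes in $N_*$. For $\beta\in X_1$, let
$$B_\beta:=\{\nu<\omega_{n-1}\mid\nu\ge\dom(t_1)\ \&\ r^\nu_\beta\in\mathcal T\}.$$
Then $B_\beta\s M\cap N_*$. By Lemma~\ref{splitting}(2), $B_\beta$ is infinite whenever $\beta\notin N_*$.

\begin{defn}\label{level} Let $l$ be the least integer for which there is a club in $\lambda$ each of whose proper initial segments is covered by an element of $M$ of size $\le\aleph_l$. Let $D^-$ be such a club.
\end{defn}

As $X\s M$, we have $l\le n-1$. Let $D$ be the club of all $\delta<\lambda$ at which $D^-$ and all the sets $X(t)$ for $t\in\mathcal T$ accumulate. For $\delta\in D$, let
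$$\theta_\delta:=\min(M\setminus\delta).$$
By Lemma~\ref{next}, $C_{\theta_\delta}$ accumulates at $\delta$. Moreover,
\begin{equation}\label{short}
\otp(C_{\theta_\delta})\le\omega_l.
\end{equation}
To see this, take $A\in M$ of size $\le\aleph_l$ covering $D^-\cap\delta$. Then $\sup(A\cap\theta_\delta)$ is an element of $M$ that is $\ge\delta$, so it equals $\theta_\delta$.

Fix a continuous $\in$-chain $\langle N_i\mid i<\omega_1\rangle$ of models containing $D$. Then $E:=\{\delta_{N_i}\mid i<\omega_1\}$ is a subclub of $D$. An ordinal is \emph{special} iff it is $\delta_N$ for a model $N$ containing $E$. The special ordinals form a cofinal subset of $E$.

\begin{lemma}\label{gaps} If $\delta$ is special and $C\in M$ is a set of ordinals with $\otp(C)\le\omega_l$, then $E\setminus C$ accumulates at $\delta$.
\end{lemma}
\begin{proof} Let $N$ witness that $\delta$ is special. If the conclusion fails, then some final segment $E'\in N$ of $E$ satisfies $E'\cap\delta\s C$. For every $\xi\in X\cap N$, the set $E'\cap\xi$ is then covered by $C\cap\xi$. This is an element of $M$ and a proper initial segment of $C$, so it has size $<\aleph_l$. By elementarity, every proper initial segment of $E'$ is covered by an element of $M$ of size $<\aleph_l$. This is absurd if $l=0$, and contradicts the choice of $l$ otherwise.
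\end{proof}

\begin{lemma}\label{blocks} Let $2\le m<\omega$. There are $\eta\in X$, a special ordinal $\delta^*$, an ordinal $\epsilon^*\in E\cap(\eta,\delta^*)$, and ordinals $\iota_0,\iota_1$ such that the following hold, where $C^*:=C_{\theta_{\delta^*}}$.
\begin{enumerate}
\item $C^*\cap[\eta,\epsilon^*]=\emptyset$, $\otp(C^*\cap\eta)\le\iota_0$, and $\iota_1<\otp(C^*\cap\delta^*)$.
\item Suppose that $\eta\le\gamma_1<\epsilon_1\le\gamma_2<\cdots\le\gamma_m<\epsilon_m$, with every $\epsilon_j$ in $E$. Then there is $\delta\in D$ with $\gamma_m<\delta\le\theta_\delta<\epsilon_m$ such that:
\begin{itemize}
\item $C_{\theta_\delta}\setminus\eta$ is covered by the intervals $(\gamma_j,\epsilon_j)$ and meets each of them;
\item $\otp(C_{\theta_\delta}\cap\epsilon_1)>\iota_0$ and $\otp(C_{\theta_\delta}\cap\epsilon_{m-1})\le\iota_1$.
\end{itemize}
\end{enumerate}
\end{lemma}
\begin{proof} Let $\delta^*$ be any special ordinal. By Lemma~\ref{next}, $\mu:=\otp(C^*\cap\delta^*)$ has the form $\sup(M\cap\omega_i)$, so it belongs to $N_0$. As $\cf(\mu)=\cf(\delta^*)=\omega$, the set $N_0\cap\mu$ is cofinal in $\mu$. By \eqref{short} and Lemma~\ref{gaps}, $E\setminus C^*$ accumulates at $\delta^*$. We may therefore choose, in this order:
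\begin{itemize}
\item $\epsilon^*=\epsilon^*_1\in E\cap\delta^*\setminus C^*$, and $\eta\in X\cap\epsilon^*_1$ above $\sup(C^*\cap\epsilon^*_1)$;
\item $\iota_0\in N_0\cap\mu$ with $\otp(C^*\cap\eta)\le\iota_0$;
\item $\epsilon_2^*<\cdots<\epsilon_m^*$ in $E\cap\delta^*\setminus C^*$ such that $\otp(C^*\cap\epsilon_2^*)>\iota_0$ and $C^*$ meets $(\epsilon^*_j,\epsilon^*_{j+1})$ whenever $1\le j<m$;
\item $\iota_1\in N_0\cap\mu$ with $\otp(C^*\cap\epsilon^*_m)\le\iota_1$.
\end{itemize}
Then Clause~(1) holds.

For Clause~(2), consider increasing sequences $\langle x_1,y_1,\ldots,x_j,y_j\rangle$ of elements of $X$ above $\eta$, with $j\le m$. If $j=m$, call the sequence \emph{good} iff there is $\delta\in D$ with $\theta_\delta<y_m$ for which the two bullets of Clause~(2) hold with $(x_i,y_i)$ in place of $(\gamma_i,\epsilon_i)$. If $j<m$, call it good iff, for every $x\in X$ above $\eta$ and above its entries, there is $y$ such that appending $x,y$ gives a good sequence. The set of good sequences belongs to every $N_i$ with $\delta_{N_i}>\eta$.

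\begin{claim} The empty sequence is good.
\end{claim}
\begin{proof} Let $y_0^*:=\eta$. For $1\le j<m$, pick $y_j^*\in X\cap\epsilon^*_{j+1}$ above $\sup(C^*\cap\epsilon^*_{j+1})$. Pick $y_m^*\in X$ above $\theta_{\delta^*}$. We show by downward induction on $j\le m$ that $\langle x_1,y_1^*,\ldots,x_j,y_j^*\rangle$ is good whenever $x_i\in X\cap(y^*_{i-1},\epsilon^*_i)$ for $1\le i\le j$.

For $j=m$, this is witnessed by $\delta^*$. For $j<m$, the sequence belongs to the model $N$ of our chain with $\delta_N=\epsilon^*_{j+1}$. By the inductive hypothesis, no $x\in X\cap N$ is a counterexample to its being good. By elementarity, there is no counterexample at all.
\end{proof}

Given intervals as in Clause~(2), build a good sequence of length $2m$ as follows. At step $j$, pick $x_j\in X\cap(\gamma_j,\epsilon_j)$. The sequence built so far belongs to the model $N$ of our chain with $\delta_N=\epsilon_j$, so we may find the next entry $y_j$ below $\epsilon_j$. Let $\delta$ witness that the final sequence is good. Since $x_m\in M\cap\theta_\delta$, we have $\delta>x_m>\gamma_m$. So $\delta$ is as required.
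\end{proof}

\begin{cor}\label{pairs} For every $k<\omega$, there are $\delta<\delta'$ in $D$ with $o(\theta_\delta,\theta_{\delta'})=k$.
\end{cor}
\begin{proof} Apply Lemma~\ref{blocks} with $m:=k+2$. Let $\delta':=\delta^*$, $\gamma_1:=\eta$ and $\epsilon_1:=\epsilon^*$. Pick $\epsilon_2<\cdots<\epsilon_m$ in $E\cap\delta^*\setminus C^*$ such that $\otp(C^*\cap\epsilon_2)>\iota_1$ and, for $2\le j\le m$, the ordinal $\gamma_j:=\sup(C^*\cap\epsilon_j)$ is above $\epsilon_{j-1}$. Let $\delta$ be given by Clause~(2), and write $C:=C_{\theta_\delta}$.

The $m$ largest elements of $\Osc(C,C^*)$ are the ordinals $\xi_j:=\min(C^*\setminus\epsilon_j)$ for $1\le j\le m$. We have $\otp(C\cap\xi_1)>\iota_0\ge\otp(C^*\cap\xi_1)$. For $1<j<m$, we have $C\cap\xi_j=C\cap\epsilon_j$, and hence $\otp(C\cap\xi_j)\le\iota_1<\otp(C^*\cap\xi_j)$. So $o(\theta_\delta,\theta_{\delta'})=m-2=k$.
\end{proof}

\section{Proof of Theorem~\ref{main}}\label{cases}

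Fix a color $k<\omega$. The proof is split into three cases, which use Clauses (2), (3) and (4) of Definition~\ref{defc}, respectively. In each case, the set $u$ that we construct lies in $X_0\cup X_1\cup X_2$, has its maximum in $X_1$, and has an element outside $X_1$.

\subsection{Case I} Suppose that, for every finite $p\s X$, there are uncountably many $\beta\in X_1$ for which $B_\beta\cap\sk(p\cup\{\beta\})$ is finite.

Let $\delta<\delta'$ be given by Corollary~\ref{pairs}. By minimality, there is a finite $p\s X_0\setminus\delta'$ with $\theta_\delta,\theta_{\delta'}\in\sk(p)$. By enlarging $p$, we may assume that $|p|\ge n$ and that $\theta_\delta,\theta_{\delta'}\in p^*$, in the notation of Definition~\ref{phi}. Pick $\beta\in X_1\setminus N_*$ above $\max(p)$ for which $B_\beta\cap\sk(p\cup\{\beta\})$ is finite.

The set $B:=B_\beta\setminus\sk(p\cup\{\beta\})$ is infinite and disjoint from $K(p\cup\{\beta\})$, and $B\s\omega_{n-1}\le\beta$. By Lemma~\ref{saving}, there are $\nu<\nu'$ in $B$ and $v\s p\cup\{\beta\}$ such that $\beta\in v$, $|v|\le n-1$, and $p\s F(v\cup\{\nu,\nu'\})$. By adding points of $p$, we may assume that $|v|=n-1$. Then $H:=\Phi(v\cup\{\nu,\nu'\})$ is a finite subset of $M$ containing $\theta_\delta$ and $\theta_{\delta'}$.

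As $\delta,\delta'\in D$, we may pick $\alpha\in X(r_\beta^\nu)$ and $\alpha'\in X(r_\beta^{\nu'})$ such that $\alpha<\delta<\alpha'<\delta'$ and $H$ is disjoint from $[\alpha,\delta)\cup[\alpha',\delta')$. Since $H\s M$, it follows that
$$\min(H\setminus\alpha)=\theta_\delta\quad\text{and}\quad\min(H\setminus\alpha')=\theta_{\delta'}.$$

Let $u:=\{\alpha,\alpha'\}\cup v$. Its two least elements are $\alpha$ and $\alpha'$. For every $x\in v\setminus\{\beta\}$, we have $\nu'>\nu>\Delta(t_0,t_1)=\Delta(x,\beta)$. So Definition~\ref{defc}(2) applies, and $c(u)=o(\theta_\delta,\theta_{\delta'})=k$.

\subsection{Case II} Suppose that $\omega_1\s M$, and that every countable subset of $M$ lies in the hull of a finite subset of $X$.

\begin{lemma}\label{limits} For every $\xi<\omega_1$, there are a countable $Z\s X$, a finite $\Theta\s\omega_n$, and a node $t\in\mathcal T$ extending $t_1$, such that:
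\begin{enumerate}
\item $\xi\in\sk(\Theta)$;
\item $\Theta\s L_n(w)$ for every finite $w\s\omega_n$ with $Z\s\sk(w)$;
\item for every finite $H\s\omega_n$ with $\Theta\s H$ and every $s\in\mathcal T$ extending $t$, there is $\alpha\in Z(s)$ with $\Lambda(H,\alpha)=\Theta$.
\end{enumerate}
\end{lemma}
\begin{proof} Say that $W\s X$ \emph{omits} $\xi$ iff $\xi\notin\sk(W)$. By minimality, such sets are countable. So, for $s\in\mathcal T$ and $j<\omega$, the set $X(s)$ is not a union of $j$ sets that omit $\xi$. Omitting $\xi$ is a property of finite character, and so, by compactness, some finite subset of $X(s)$ is not such a union either. Choose one for each pair $(s,j)$, and let $Z$ be the union of the chosen sets.

Let $J_n$ be the ideal on $Z$ generated by the subsets that omit $\xi$, let $g_n$ be the identity on $Z$, and let $s_n:=t_1$. By downward recursion, we define ideals $J_i$ on $Z$, maps $g_i:Z\rightarrow\omega_i$ and nodes $s_i\in\mathcal T$ such that
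\begin{equation}\label{positive}
Z(s)\notin J_i\text{ for every }s\in\mathcal T\text{ extending }s_i.
\end{equation}
This holds for $i=n$, by the choice of $Z$.

Given these objects for some $i\ge1$, let $\vartheta_i$ be the least ordinal such that, for some $s\in\mathcal T$ extending $s_i$,
$$\{\alpha\in Z(s)\mid g_i(\alpha)>\vartheta_i\}\in J_i.$$
Let $s_{i-1}$ be such an $s$. By \eqref{positive} and the minimality of $\vartheta_i$, we have $\vartheta_i\in\cl(\im(g_i))$. In particular, $\vartheta_i<\omega_i$.

Let $J_{i-1}$ be the ideal generated by $J_i$, the set $Z\setminus Z(s_{i-1})$, and the sets $\{\alpha\in Z\mid g_i(\alpha)\le\mu\}$ for $\mu<\vartheta_i$. The minimality of $\vartheta_i$ ensures that \eqref{positive} holds for $i-1$. Let $g_{i-1}(\alpha):=e_{\vartheta_i}(g_i(\alpha))$ if $g_i(\alpha)\le\vartheta_i$, and let $g_{i-1}(\alpha):=0$ otherwise.

Finally, let $t:=s_0$ and $\Theta:=\{\vartheta_1,\ldots,\vartheta_n\}$.

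(1) Let $W$ be the set of $\alpha\in Z$ such that $g_i(\alpha)\le\vartheta_i$ whenever $1\le i\le n$. Its complement is in $J_0$, so $W\notin J_0$, and hence $\xi\in\sk(W)$. Every $\alpha\in W$ is definable from $\Theta$ and the natural number $g_0(\alpha)$. So $W\s\sk(\Theta)$.

(2) We have $\im(g_{i-1})\s\sk(\cl(\im(g_i)))$. By downward induction, $\im(g_i)\s L_{n-i}(w)$ and $\vartheta_i\in L_{n-i+1}(w)$.

(3) For all $\alpha\in Z$ outside a set in $J_0$, and for $1\le i\le n$, the ordinal $g_i(\alpha)$ is at most $\vartheta_i$ and is above every element of $H\cap\vartheta_i$. For such an $\alpha$, $\min(H\setminus g_i(\alpha))=\vartheta_i$ for all $i$, so that $\Lambda(H,\alpha)=\Theta$. By \eqref{positive}, there is such an $\alpha$ in $Z(s)$.
\end{proof}

For each $\xi<\omega_1$, let $Z_\xi$, $\Theta_\xi$ and $t^\xi$ be given by the lemma. Then $\sigma_\xi:=\hgt(\Theta_\xi)$ is greater than $\xi$. Fix $t\in\mathcal T$ and an uncountable $I\s\omega_1$ such that $t^\xi=t$ for all $\xi\in I$.

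Let $\zeta\in I$. By the case hypothesis and minimality, there is a finite $p\s X_0$, of size at least $n$ and lying above $\bigcup_{\xi\le\zeta}Z_\xi$, such that
$$\zeta\cup(M\cap N_*)\cup\bigcup\nolimits_{\xi\le\zeta}Z_\xi\s\sk(p).$$
Pick $\beta_\zeta\in X(t)\setminus N_*$ above $\max(p)$. By Lemma~\ref{generators}, there is $w_\zeta\s p\cup\{\beta_\zeta\}$ of size $n$ such that $\beta_\zeta\in w_\zeta$ and $p\s\sk(w_\zeta)$. Let $\tau_\zeta:=\hgt(w_\zeta)$, so that $\tau_\zeta\ge\zeta$.

By shrinking $I$, we may assume that $\tau_\zeta<\xi$ for all $\zeta<\xi$ in $I$. Fact~\ref{moore} gives $\xi,\zeta\in I$ with $\sigma_\xi<\tau_\zeta$ and $h(\sigma_\xi,\tau_\zeta)=k$. Necessarily, $\xi\le\zeta$. Write $w:=w_\zeta$ and $\beta:=\beta_\zeta$. By Lemma~\ref{limits}(2) and the choice of $w$, both $\Theta_\xi$ and $B_\beta$ are subsets of $L_n(w)$.

By Lemma~\ref{splitting}(2), $B_\beta\setminus\dom(t)$ is infinite. Pick $\nu$ in this set for which $H:=L_n(w)[\nu]$ includes $\Theta_\xi$. The node $r^\nu_\beta$ is in $\mathcal T$ and extends $t$. So Lemma~\ref{limits}(3) gives $\alpha\in Z_\xi$ with $\Delta(\alpha,\beta)=\nu$ and $\Lambda(H,\alpha)=\Theta_\xi$.

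Let $u:=\{\alpha\}\cup w$. Then $\alpha=\min(u)$, and $\nu>\Delta(x,\beta)$ for every $x\in w\setminus\{\beta\}$. So Definition~\ref{defc}(3) applies, and $c(u)=h(\sigma_\xi,\tau_\zeta)=k$.

\subsection{Case III} Suppose that neither of the previous cases holds.

As Case~I fails, we may fix a finite $p^\dagger\s X$ such that $B_\beta\cap\sk(p^\dagger\cup\{\beta\})$ is infinite for all but countably many $\beta\in X_1$. Call such a $\beta$ \emph{typical}. Let $\eta$ be given by Lemma~\ref{blocks} for $m:=k+2$.

\begin{lemma}\label{rectangle} There are special ordinals $\delta_0<\delta_1$ above $\eta$, and a set $z\in[X]^{n-l}$ with maximum $\beta$, such that:
\begin{enumerate}
\item $\beta$ is a typical element of $X_1$ above $\delta_1$, and $z\setminus\{\beta\}\s X_0$;
\item if $l>0$, then $\min(z)\ge\delta_1$;
\item some $A^z_j$ accumulates at $\delta_1$;
\item for every $\delta\in D\cap(\delta_0,\delta_1)$, there is $v\in[X_2\cap\beta]^l$ such that
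$$p^\dagger\cup\{\theta_\delta\}\s\sk(z\cup v)\quad\text{and}\quad\eta<\min(z\cup v)<\delta_0.$$
\end{enumerate}
\end{lemma}
\begin{proof} $\br$ Suppose first that $l=0$. Then $M$ has countable sets of ordinals of arbitrarily large countable order type as elements, and hence $\omega_1\s M$. As Case~II fails, there is a countable $Z\s M$ that does not lie in the hull of any finite subset of $X$. By minimality, we may fix a special $\delta_0>\eta$ with $Z\s\sk(X_0\cap(\eta,\delta_0))$.

Fix a special $\delta_1>\delta_0$, and a countable closed $A\in M$ with $D^-\cap\delta_1\s A\s\omega_n$. Pick a finite $p\s X_0\setminus\delta_1$ of size at least $n$ with $p^\dagger\cup\{A\}\s\sk(p)$, and pick a typical $\beta>\max(p)$. By the choice of $Z$, there is $\alpha_0\in X_0\cap(\eta,\delta_0)$ outside $\sk(p\cup\{\beta\})$.

By Lemma~\ref{generators}, the set $p\cup\{\alpha_0,\beta\}$ has a subset $z$ of size $n$ that contains $\beta$ and has the same hull. Necessarily, $\alpha_0\in z$. Since $A$ is a countable element of $\sk(z)$, Clause~(3) holds, and $\theta_\delta=\delta\in\sk(z)$ for every $\delta\in D\cap\delta_1$. So Clause~(4) holds with $v=\emptyset$.

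$\br$ Suppose now that $l>0$. Let $\delta_0<\delta_1$ be any special ordinals above $\eta$. Fix $A\in M$ of size $\le\aleph_l$ with $D^-\cap\delta_1\s A\s\omega_n$. Let
$$Y:=X_2\cap(\eta,\delta_1),\qquad Q:=\{\min(A\setminus x)\mid x\in Y\},\qquad P:=\sk(Q).$$
Note that $P\s M$. For $i\le n$, let $\mu_i:=\min(M\setminus\sup(P\cap\omega_i))$, so that $\mu_i\le\omega_i$. The next claim says that these finitely many ordinals serve for all $\delta$ at once.

\begin{claim}\label{constants} For every $\delta\in D\cap(\delta_0,\delta_1)$, we have $\theta_\delta\in\sk(Q\cup\{\mu_0,\ldots,\mu_n\})$.
\end{claim}
\begin{proof} Both $Y$ and $A$ accumulate at $\delta$ and at $\delta_1$, and hence so does $Q$. Let $\gamma:=\min(P\setminus\delta)$. By Lemma~\ref{next}, $C_\gamma$ accumulates at $\delta$, and $\otp(C_\gamma\cap\delta)=\sup(P\cap\omega_i)$, where $\omega_i=\cf(\gamma)$.

Let $\vartheta$ be the supremum of the first $\mu_i$ elements of $C_\gamma$. Then $\vartheta\in M$ and $\vartheta\ge\delta$, so that $\vartheta\ge\theta_\delta$. On the other hand, $\otp(C_\gamma\cap\theta_\delta)$ is an element of $M$ that is at least $\sup(P\cap\omega_i)$. It is therefore at least $\mu_i$, so that $\vartheta\le\theta_\delta$. Thus $\theta_\delta=\vartheta$ is definable from $\gamma$ and $\mu_i$.
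\end{proof}

Use minimality twice to pick finite sets $q\s X_2\setminus\delta_1$ and $p\s X_0\setminus\delta_1$, each of size at least $n$, such that
$$p^\dagger\cup\{A,\mu_0,\ldots,\mu_n\}\s\sk(q)\quad\text{and}\quad q\s\sk(p).$$
Pick a typical $\beta>\max(p\cup q)$. By Lemma~\ref{generators}, there is $z\s p\cup\{\beta\}$ of size $n-l$ such that $\beta\in z$ and $p\s\sk(z\cup\omega_l)$. Clauses (1) and (2) hold.

The set $A\cup q$ is an element of $\sk(z\cup\omega_l)$. So it equals $f_j(z,\vec\iota)$ for some $j<\omega$ and some tuple $\vec\iota$ from $\omega_l$. As $\vec\iota$ varies, take the union of those values $f_j(z,\vec\iota)$ that are subsets of $\omega_n$ of size $\le\aleph_l$, and let $A'$ be its closure. Then $A'\in\sk(z)$, $|A'|\le\aleph_l$, and $A\cup q\s A'\s\omega_n$. This gives Clause~(3).

Fix an injection $e:A'\rightarrow\omega_l$ in $\sk(z)$, and define $g:Y\cup q\rightarrow\omega_l$ via
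$$g(x):=e(\min(A'\setminus x)).$$
Clearly, $g(x)\in\sk(z\cup\{x\})$. In the other direction, $x=e^{-1}(g(x))$ for $x\in q$, and $\min(A\setminus x)=\min(A\setminus e^{-1}(g(x)))$ for $x\in Y$.

To verify Clause~(4), let $\delta\in D\cap(\delta_0,\delta_1)$. By Claim~\ref{constants}, the choice of $q$, and the last two identities, there is a finite set $y$ with $q\s y\s Y\cup q$ such that
$$p^\dagger\cup\{\theta_\delta\}\s\sk(z\cup g[y]).$$

\begin{claim} There is $\alpha_0\in Y\cap\delta_0$ with $g(\alpha_0)>\max(g[y])$.
\end{claim}
\begin{proof} The set $S:=\cl(e^{-1}[\max(g[y])+1])$ is an element of $M$ of size $<\aleph_l$. By Lemma~\ref{gaps}, there is $\epsilon\in E\cap(\eta,\delta_0)$ outside $S$. As $S$ is closed and $Y$ accumulates at $\epsilon$, we may pick $\alpha_0\in Y\cap\epsilon$ with $S\cap[\alpha_0,\epsilon]=\emptyset$. Since $\epsilon\in A'$, the ordinal $\min(A'\setminus\alpha_0)$ lies in $[\alpha_0,\epsilon]$, and hence outside $S$.
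\end{proof}

Apply Lemma~\ref{generators} to the finite subset $g[y\cup\{\alpha_0\}]$ of $\omega_l$, whose maximum is $g(\alpha_0)$. We get $v\s y\cup\{\alpha_0\}$ such that $\alpha_0\in v$, $|v|\le l$, and $g[y]\s\sk(g[v])$. By adding points of $q$, we may assume that $|v|=l$. As $g[v]\s\sk(z\cup v)$, the set $v$ is as required.
\end{proof}

Let $\delta_0$, $\delta_1$, $z$ and $\beta$ be given by the preceding lemma. Apply Lemma~\ref{walk} to $z$, $M$ and $\delta_1$, to get $\zeta<\delta_1$ and a set $C'\in M$ of order type at most $\omega_l$. Both $C'$ and, by Lemma~\ref{gaps}, $E\setminus C'$ accumulate at $\delta_1$. So we may pick $\epsilon_1<\cdots<\epsilon_m$ in $E\cap\delta_1\setminus C'$ such that the ordinals $\gamma_j:=\sup(C'\cap\epsilon_j)$ satisfy
$$\max\{\delta_0,\zeta\}<\gamma_1<\epsilon_1<\gamma_2<\cdots<\gamma_m<\epsilon_m.$$

Let $\delta$ be given by Lemma~\ref{blocks}(2), and write $C:=C_{\theta_\delta}\setminus\eta$. The set $C$ is covered by the intervals $(\gamma_j,\epsilon_j)$ and meets each of them, so that $|\Osc(C,C')|=m$. In addition, $\gamma_2\in C'$ and $\zeta<\min(C)<\gamma_2<\theta_\delta<\delta_1$, so that
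$$\Gamma_z(\min(C),\theta_\delta)=C'.$$

Let $v$ be given by Lemma~\ref{rectangle}(4) for this $\delta$, and let $w:=z\cup v$. Then $|w|=n$. As $\eta<\min(w)<\gamma_1$, we have $C_{\theta_\delta}\setminus\min(w)=C$. As $z\setminus\{\beta\}\s X_0$ and $v\s X_2$, we have $z=\{x\in w\mid r_x\le_{\lex}r_\beta\}$.

Since $\beta$ is typical and $p^\dagger\cup\{\beta\}\s\sk(w)$, the set $B_\beta\cap L_0(w)$ is infinite. Pick $\nu$ in this set such that $H:=L_0(w)[\nu]$ contains $\theta_\delta$. Then pick $\alpha\in X(r_\beta^\nu)\cap\delta$ above every element of $(H\cup w)\cap\delta$. As $H\s M$, we have $\min(H\setminus\alpha)=\theta_\delta$. Let $u:=w\cup\{\alpha\}$.

We check that $u$ falls under Clause~(4) of Definition~\ref{defc}, using the notation of that definition. The largest $\nu_i$ is $\nu$, and it is attained only at $\alpha$. The others are $\Delta(t_0,t_1)$ at the points of $z\setminus\{\beta\}$, and the smaller value $\Delta(t_1,t_2)$ at the points of $v$.
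\begin{itemize}
\item Clause~(1) fails. Otherwise $|z\setminus\{\beta\}|\le1$ and $|v|\le1$, so that $n=3$ and $l=1$. By Lemma~\ref{rectangle}(2), the point $x$ of $z\setminus\{\beta\}$ is then above $\alpha$, whereas $\Delta(x,\beta)<\nu$.
\item Clauses (2) and (3) fail, because $\nu_0=\min_{i<n}\nu_i$. Indeed, $u_0=\min(w)$, and by Lemma~\ref{rectangle}(2), this point is in $v$ unless $v$ is empty.
\end{itemize}

So Clause~(4) applies, with $u_j=\alpha$. By the above, the objects that it computes are $w$, $z$, $\theta_\delta$ and $C$. Therefore
$$c(u)=|\Osc(C,C')|-2=m-2=k.$$
This completes the proof of Theorem~\ref{main}.\qed

\end{document}
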